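\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}
\newcommand{\HD}{\dim_H}
\newcommand{\PD}{\dim_P}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
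\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mob}{Mob}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Hensley's asymptotic formula for systems of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hausdorff dimension of the set of $m\times n$ matrices that are badly approximable with constant $\kappa$. For $m=n=1$, Hensley found its terms of order $\kappa$ and $\kappa^2\log\kappa$ in 1992. In all other dimensions only the linear term, due to Simmons, was known. For all $m,n$ and all norms, we prove an asymptotic expansion through order $\kappa^{m+n}$ with a power saving in the error. There are no logarithms below order $m+n$. At that order there appears a polynomial in $\log\kappa$ of degree exactly $m+n-1$, whose leading coefficient we compute in closed form. In place of continued fractions, the proof uses a formula, accurate to every order in $\kappa$, that expresses the dimension through the probability that a random lattice misses a bounded region, together with a sieve for this probability.
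\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Jarn\'ik's proof \cite{Jarnik} that the badly approximable numbers have full Hausdorff dimension was quantitative: he estimated the dimension of the set $F_{\le N}$ of numbers whose partial quotients do not exceed $N$. Kurzweil \cite{Kurzweil} showed that the codimension has order $1/N$, and Hensley \cite{Hensley} proved that
\[
\HD(F_{\le N})=1-\frac{6}{\pi^2}\frac1N-\frac{72}{\pi^4}\frac{\log N}{N^2}+O\Big(\frac1{N^2}\Big).
\]
Das, Fishman, Simmons and Urba\'nski \cite{DFSU} continued this expansion to all orders. Both \cite{Hensley} and \cite{DFSU} perturb the transfer operator of the Gauss map. The introduction of \cite{DFSU} raises the problem of finding analogues in the other settings to which Jarn\'ik's theorem has been extended.

The most classical of these settings is that of systems of linear forms. Fix $m,n\ge1$ and norms on $\R^m$ and $\R^n$, whose unit balls have volumes $V_1$ and $V_2$. Put
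\[
d=m+n,\qquad \theta=\frac{mn}{d}\cdot\frac{V_1V_2}{2\zeta(d)}.
\]
For $\kappa>0$, let $\Bad(\kappa)=\Bad_{m,n}(\kappa)$ be the set of real $m\times n$ matrices $A$ such that
\[
\|A\qq+\pp\|^m\|\qq\|^n>\kappa
\]
for all but finitely many $(\pp,\qq)\in\Z^m\times(\Z^n\setminus\{0\})$. Let $\Bad^*(\kappa)$ be the subset for which there are no exceptions. When $m=n=1$ and both norms are the absolute value, Hensley's theorem reads
\begin{equation}\label{hensley}
\HD(\Bad(\kappa))=1-\frac6{\pi^2}\kappa+\frac{72}{\pi^4}\kappa^2\log\kappa+O(\kappa^2),
\end{equation}
see \cite[\S1.3]{Simmons}. In general, Schmidt \cite{Schmidt69} proved that $\HD(\Bad(\kappa))\to mn$ as $\kappa\to0$. After estimates of the rate by Weil \cite{Weil} and by Broderick and Kleinbock \cite{BK}, Simmons \cite[Theorem 1.3]{Simmons} obtained
\begin{equation}\label{simmons}
\HD(\Bad(\kappa))=mn-\theta\kappa+o(\kappa).
\end{equation}
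To our knowledge \eqref{simmons} has not been sharpened for any $(m,n)\ne(1,1)$; see the introduction of \cite{YZ} for a recent account.

What is the true size of the error in \eqref{simmons}, and what becomes of Hensley's logarithm? A term $h^2\log h$ is expected in the escape rate of an expanding circle map through a hole of size $h$ \cite{Dettmann}, so one might guess that \eqref{hensley} keeps its shape in all dimensions. Our main theorem shows that the logarithm appears only at order $m+n$.

\begin{theorem}\label{main}
There exist $\eta>0$, real numbers $a_1=\theta,a_2,\dots,a_{d-1}$, and a real polynomial $P$ of degree $d-1$ such that, as $\kappa\to0$,
\begin{equation}\label{mainformula}
\HD(\Bad(\kappa))=mn-\sum_{r=1}^{d-1}a_r\kappa^r+\kappa^dP(\log\kappa)+O(\kappa^{d+\eta}).
\end{equation}
The leading coefficient of $P$ is
\begin{equation}\label{leading}
\frac{d^{\,d-1}\,\theta^d}{(d-1)!\,(m-1)!\,(n-1)!\,m^n\,n^m}.
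\end{equation}
If $d\ge3$, then $a_2>0$. The same expansion holds for $\Bad^*(\kappa)$, and for the packing dimensions of both sets.
\end{theorem}

Thus for $d\geq3$ the error in \eqref{simmons} has order exactly $\kappa^2$. The proof expresses all the coefficients through explicit integrals over Euclidean space; see \eqref{P0}, \eqref{coefficients} and \eqref{a2}. For pairs of real numbers with the maximum norm ($m=2$, $n=1$), we get
\[
\HD(\Bad(\kappa))=2-\frac{8}{3\zeta(3)}\kappa-a_2\kappa^2+\frac{128}{3\zeta(3)^3}\kappa^3\log^2\kappa+O(\kappa^3|\log\kappa|).
\]
In the setting of \eqref{hensley}, the number \eqref{leading} is Hensley's $72/\pi^4$, and the constant term of $P$ has a closed form as well. With $\gamma$ denoting Euler's constant,
\begin{equation}\label{dimone}
\HD(\Bad(\kappa))=1-\frac6{\pi^2}\kappa+\frac{72}{\pi^4}\kappa^2\Big(\log\kappa-1+\gamma-\frac{\zeta'(2)}{\zeta(2)}\Big)+O(\kappa^{2+\eta}).
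\end{equation}

The role of the operator equation of \cite{DFSU} is played by our second theorem, which is accurate to every order. Let $\Phi_\kappa(T)$ be the probability that a Haar-random unimodular lattice in $\R^m\times\R^n$ contains no vector $(x,y)$ with
\[
0<\|x\|^m\|y\|^n\le\kappa,\qquad 1\le \|y\|/\|x\|\le e^T.
\]

\begin{theorem}\label{finitetime}
Fix an even integer $R\ge4$. If $\kappa$ is sufficiently small, $|\log\kappa|^2\le T\le|\log\kappa|^3$, and $e^T\in\N$, then
\[
\HD(\Bad(\kappa))=mn+\frac1T\log\frac{\Phi_\kappa((R+1)T)}{\Phi_\kappa(RT)}+O_R\big((\kappa T)^{R/4}\big).
\]
The same formula holds for $\Bad^*(\kappa)$, and for the packing dimensions of both sets.
\end{theorem}

By the invariance of Haar measure, interchanging the normed spaces $\R^m$ and $\R^n$ does not change $\Phi_\kappa$. This gives a transference principle for dimensions.

\begin{corollary}
For every $M$ we have $\HD(\Bad_{m,n}(\kappa))=\HD(\Bad_{n,m}(\kappa))+O_M(\kappa^M)$, where both sets are defined using the same two normed spaces.
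\end{corollary}

The shape of \eqref{mainformula} can be explained as follows. We sieve $\Phi_\kappa(T)$ into terms that count linearly independent $r$-tuples of lattice vectors, $0\le r\le d$. For $r<d$, such tuples are distributed according to Lebesgue measure, so the $r$th term is exactly proportional to $\kappa^r$. But $d$ independent lattice vectors have determinant at least $1$ in absolute value. This prevents them from all being good approximations at comparable heights. The excluded configurations of logarithmic heights fill, roughly, a $(d-1)$-dimensional simplex of diameter $\asymp|\log\kappa|$, and its volume produces \eqref{leading}.

Several ingredients come from earlier work. As in \cite{BK,Simmons}, we use Dani's correspondence \cite{Dani} and exponential mixing. The comparison of two independent copies in Lemma \ref{replica} is a form of the duplicate variables device of statistical mechanics, cf.\ \cite{Ginibre}. Sieving a random lattice by linearly independent tuples goes back to Schmidt \cite{Schmidt58,Schmidt59}, whose sieve inequalities were developed further by Kim \cite{Kim} and Klartag \cite{Klartag}. We need an identity, and take it from Whitney's broken circuit theorem \cite{Whitney}.

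\bigskip
{\bf Outline.} Section \ref{seclattices} collects the facts we need about the space of lattices, and Section \ref{secfinite} proves Theorem \ref{finitetime}. In Section \ref{secsieve} we set up the sieve. Its terms of rank less than $d$ are analyzed in Section \ref{secstable}, and its last term in Section \ref{seclog}. Theorem \ref{main} is proved in Section \ref{secproof}, and Section \ref{secopen} lists some questions. Appendix \ref{appendix} derives a formula for $a_2$ and proves \eqref{dimone}.

\bigskip
{\bf Conventions.} We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ for $A\lesssim B\lesssim A$. Implied constants may depend on $m,n$, the norms, and $R$. The letters $c,\eta$ denote small positive constants which may change between statements. The bracket $[\,\cdot\,]$ around an assertion is $1$ if it is true and $0$ otherwise. Packing dimension is denoted $\PD$, and $|Y|$ is the largest absolute value of an entry of a matrix $Y$. The variables $\kappa$ and $L$ are always related by
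\[
L=\log(1/\kappa).
\]

\section{Random lattices}\label{seclattices}

For $v=(x,y)\in\R^m\times\R^n$ let
\[
\|v\|=\max(\|x\|,\|y\|),\qquad \Pi(v)=\|x\|^m\|y\|^n,\qquad \tau(v)=\log(\|y\|/\|x\|).
\]
We call $\tau(v)$, which is defined when $\Pi(v)>0$, the \emph{time} of $v$. Then
\begin{equation}\label{sizes}
\|x\|=\Pi(v)^{1/d}e^{-n\tau(v)/d},\qquad \|y\|=\Pi(v)^{1/d}e^{m\tau(v)/d}.
\end{equation}
Using $\|x\|^m$ and $\|y\|^n$ as radial variables, one finds that the image of Lebesgue measure under $(\Pi,\tau)$ is
\begin{equation}\label{volume}
2\zeta(d)\theta\;d\Pi\,d\tau.
\end{equation}
Let $S=\{v:0<\Pi(v)\le1\}$, and $S_J=\{v\in S:\tau(v)\in J\}$ for $J\subset\R$. Each $S_J$ is \emph{star-shaped}, meaning that $tS_J\subset S_J$ for $0<|t|\le1$. Let
\[
g_t=\begin{pmatrix}e^{nt/d}I_m&0\\0&e^{-mt/d}I_n\end{pmatrix},\qquad u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix}.
\]
Then $\Pi(g_tv)=\Pi(v)$, $\tau(g_tv)=\tau(v)-t$, and $g_tu_A=u_{e^tA}\,g_t$.

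Let $X$ be the space of unimodular lattices in $\R^d$ and $\mu$ its Haar probability measure. The norm of a shortest nonzero vector of $\Lambda$ is denoted $\sys(\Lambda)$. We write $\E_L$ for expectation over the lattice $\Lambda=e^{L/d}\Lambda_0$, where $\Lambda_0$ has law $\mu$. Thus
\[
\Phi_\kappa(T)=\E_L\big[\Lambda\cap S_{[0,T]}=\emptyset\big].
\]

\subsection{Mean values}
For $1\le r\le d$ let $\cG_r$ be the set of lattices $\Gamma$ with $\Z^r\subset\Gamma\subset\Q^r$, and let $D(\Gamma)$ be the index of $\Z^r$ in $\Gamma$. Hermite normal form gives
\begin{equation}\label{zeta}
\sum_{\Gamma\in\cG_r}D(\Gamma)^{-z}=Z_r(z):=\prod_{i=0}^{r-1}\zeta(z-i)\quad(\Re z>r),\qquad \#\{\Gamma\in\cG_r:D(\Gamma)\le y\}\lesssim y^r.
\end{equation}
For $v=(v_1,\dots,v_r)\in(\R^d)^r$ and $a\in\R^r$, write $a\cdot v=\sum_k a_kv_k$ and $\supp a=\{k:a_k\ne0\}$. A linearly independent tuple $v\in\Lambda^r$ has a \emph{type}
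\[
\Gamma_v=\{a\in\Q^r:a\cdot v\in\Lambda\}\in\cG_r.
\]
A star on a sum restricts it to linearly independent tuples.

\begin{lemma}
Let $f\ge0$ be measurable. For $r<d$ we have
\begin{equation}\label{meanlow}
\E_L\sideset{}{^*}\sum_{v\in\Lambda^r}f(v,\Gamma_v)=\frac{\kappa^r}{Z_r(d)}\sum_{\Gamma\in\cG_r}D(\Gamma)^{-d}\int f(v,\Gamma)\,dv,
\end{equation}
while for $r=d$ we have
\begin{equation}\label{meantop}
\int_\R e^{dL}\,\E_L\sideset{}{^*}\sum_{v\in\Lambda^d}f(v,\Gamma_v,L)\;dL=\frac1{Z_{d-1}(d)}\sum_{\Gamma\in\cG_d}D(\Gamma)^{-d}\int f\Big(v,\Gamma,\log\frac{|\det v|}{D(\Gamma)}\Big)dv.
\end{equation}
\end{lemma}
\begin{proof}
Suppose first that $f$ is supported on $\Gamma=\Z^r$. Then \eqref{meanlow} is the classical mean value formula for $r$-tuples that extend to a basis; see \cite{Siegel} and the introduction of \cite{Schmidt59}. Formula \eqref{meantop} is obtained by unfolding, since by Minkowski's formula the quotient $\{v:0<|\det v|\le e^L\}/\mathrm{GL}_d(\Z)$ has volume $\zeta(2)\cdots\zeta(d)\,e^{dL}/d$, see \cite{Siegel}.

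For general $\Gamma$, fix a basis $a^{(1)},\dots,a^{(r)}$ of $\Gamma$. The linear map $v\mapsto(a^{(i)}\cdot v)_i$ sends the tuples of type $\Gamma$ bijectively to those of type $\Z^r$. It has Jacobian $D(\Gamma)^{-d}$, and when $r=d$ it divides $|\det v|$ by $D(\Gamma)$.
\end{proof}

The case $r=1$ is Siegel's formula. Together with \eqref{volume} it gives
\begin{equation}\label{lipschitz}
1-\Phi_\kappa(T)\le\theta\kappa T,\qquad |\Phi_\kappa(T)-\Phi_{\kappa'}(T)|\le\theta|\kappa-\kappa'|T.
\end{equation}

\subsection{Equidistribution}
We use the effective equidistribution of expanding horospheres, due to Kleinbock and Margulis \cite[Theorem 2.3]{KM}. The following form is \cite[Theorem 2.5]{KMi} combined with the injectivity radius bound \cite[Proposition 3.5]{KM}. There are $c,C>0$ and $k\in\N$ such that if $0<\varepsilon\le1/2$, $\sys(\Lambda)\ge\varepsilon$ and $t\ge C\log(1/\varepsilon)$, then
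\begin{equation}\label{EEP}
\Big|\int f(Y)\psi(g_tu_Y\Lambda)\,dY-\int f\,dY\int\psi\,d\mu\Big|\lesssim\|f\|_{C^k}\|\psi\|_{C^k}\,e^{-ct}
\end{equation}
for all smooth $f$ supported in $\{|Y|\le2\}$ and all smooth $\psi$ on $X$ with bounded derivatives.

We need a version for sets that have no regularity in the expanding direction. Let $\cP_\delta$ be the set of block lower triangular $h\in\mathrm{SL}_d(\R)$ with $|h-I_d|\le\delta$.

\begin{lemma}\label{equi}
There is $c_0\in(0,1/2)$ such that the following holds for large $T$, with $\delta=e^{-c_0T}$. Let $\Lambda\in X$ satisfy $\sys(\Lambda)\ge\delta$, let $Y$ be uniformly distributed in an axis-parallel cube $U\ni0$ of side $\delta$, and let $E,E'\subset X$ be Borel sets with $\cP_\delta E\subset E'$. Then
\[
\PP(g_Tu_Y\Lambda\in E)\le\mu(E')+O(\delta).
\]
\end{lemma}
\begin{proof}
Put $t=(1-c_0)T$ and $\Lambda'=g_{c_0T}\Lambda$. Then $\sys(\Lambda')\ge\delta^2$, and the probability in question is the volume of $\{Y\in\delta^{-1}U:g_tu_Y\Lambda'\in E\}$. Choose a smooth $f\ge0$, equal to $1$ on the $\delta$-neighborhood of the unit cube $\delta^{-1}U$, with $\int f=1+O(\delta)$ and $\|f\|_{C^k}\lesssim\delta^{-k}$. Choose smooth probability densities $\varphi_1$ supported in $\cP_\delta$ and $\varphi_2$ supported in $\{|Y'|\le1\}$, with $C^k$ norms $\delta^{-O(1)}$, and set
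\[
\psi(z)=\iint[\,hu_{Y'}z\in E'\,]\,\varphi_1(h)\varphi_2(Y')\,dh\,dY'\qquad(z\in X).
\]
The map $(h,Y')\mapsto hu_{Y'}$ is a diffeomorphism onto an open subset of $\mathrm{SL}_d(\R)$. So $\psi$ is the convolution of the indicator of $E'$ with a smooth compactly supported probability density. In particular $\int\psi\,d\mu=\mu(E')$ and $\|\psi\|_{C^k}\le\delta^{-O(1)}$. Since $\cP_\delta E\subset E'$,
\[
\int f(Y)\psi(g_tu_Y\Lambda')\,dY\ge\iint f(Y)\,[\,g_tu_{Y+e^{-t}Y'}\Lambda'\in E\,]\,\varphi_2(Y')\,dY\,dY'.
\]
As $e^{-t}\le\delta$, the right side is at least the probability in question. By \eqref{EEP}, the left side is $\mu(E')+O(\delta)$ if $c_0$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{finitetime}}\label{secfinite}

In this section $R\ge4$ is a fixed even integer, $\kappa$ is small, $e^T\in\N$, and we allow the slightly larger range $L^2/2\le T\le L^3$. The number $\delta=e^{-c_0T}$ is then smaller than any fixed power of $\kappa$. Put
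\[
\Lambda_k(A)=g_{kT}u_A\Z^d,\qquad H=\{\Lambda\in X:\Lambda\cap\kappa^{1/d}S_{[0,T]}\ne\emptyset\}.
\]
The \emph{cubes of generation} $k\ge0$ are the half-open cubes of the grid $\delta e^{-kT}\Z^{m\times n}$. Each has $e^{mnT}$ children.

\begin{definition}
A cube of generation $k$ is \emph{tame} if $\sys(\Lambda_k(A))\ge\delta$ for all $A$ in its closure. It is \emph{good} if moreover $k\ge1$ and $\Lambda_{k-1}(A)\notin H$ for all $A$ in its closure.
\end{definition}

If $A,A'$ lie in the closure of one cube of generation $k$, then
\begin{equation}\label{samecube}
\Lambda_k(A')=u_Y\Lambda_k(A)\quad\text{with }|Y|\le\delta.
\end{equation}
We will also use the following immediate facts.
\begin{itemize}
\item[(D1)] If $|Y|\le\delta$, then $u_Y$ changes $\log\|v\|$ by $O(\delta)$. If $\tau(v)\le1$, it also changes $\log\Pi(v)$ and $\tau(v)$ by $O(\delta)$.
\item[(D2)] If $h\in\cP_\delta$, then $h^{\pm1}$ changes $\log\|v\|$ by $O(\delta)$. If $\tau(v)\ge-1$, it also changes $\log\Pi(v)$ and $\tau(v)$ by $O(\delta)$. Moreover $g_t\cP_\delta g_{-t}\subset\cP_\delta$ for $t\ge0$.
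\end{itemize}

\subsection{Approximate independence}
Let $C$ be a tame cube of generation $k$ and $\PP_C$ the normalized Lebesgue measure on $C$. For $A\in C$ and $i\ge1$, let $\xi_i(A)=0$ if the cube of generation $k+i$ containing $A$ is good, and $\xi_i(A)=1$ otherwise. On $(X,\mu)$ define $\bar\xi_i(\Lambda)=[g_{iT}\Lambda\in H]$.

\begin{lemma}\label{law}
With $\PP_C$-probability $1-O(\delta)$, the cubes of generations $k+1,\dots,k+R+2$ containing $A$ are tame. The law of $(\xi_2,\dots,\xi_{R+2})$ is within $O(\delta)$ of the law of $(\bar\xi_0,\dots,\bar\xi_R)$ in total variation.
\end{lemma}
\begin{proof}
For $b\ge1$, let $E_b$ be the set of $\Lambda\in X$ such that for some $0\le i\le R+1$ the lattice $g_{iT}\Lambda$ has a nonzero vector $v$ satisfying one of the following:
\begin{itemize}
\item $\|v\|\le b\delta$;
\item $|\log(\Pi(v)/\kappa)|\le b\delta$ and $-b\delta\le\tau(v)\le T+b\delta$;
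\item $0<\Pi(v)\le\kappa e^{b\delta}$ and $|\tau(v)|\le b\delta$.
\end{itemize}
Fix a large constant $b$. Siegel's formula gives $\mu(E_{2b})\lesssim\delta$. By (D2) we have $\cP_\delta E_b\subset E_{2b}$, and $\bar\xi_0,\dots,\bar\xi_R$ are constant on $\cP_\delta\Lambda$ whenever $\Lambda\notin E_b$. Likewise, by \eqref{samecube} and (D1), if $\Lambda_{k+1}(A)\notin E_b$, then the cubes in the statement are tame and
\[
\xi_{i+2}(A)=\bar\xi_i(\Lambda_{k+1}(A))\qquad(0\le i\le R).
\]
Here (D1) is applied to $\Lambda_{k+i+2}(A)$, in which the relevant vectors have times in $[-T,0]$.

For fixed $A_0\in C$ we have $\Lambda_{k+1}(A)=g_Tu_Y\Lambda_k(A_0)$ with $Y=e^{kT}(A-A_0)$, so Lemma \ref{equi} applies. With $(E,E')=(E_b,E_{2b})$ it gives $\PP_C(\Lambda_{k+1}(A)\in E_b)\lesssim\delta$. If $E$ is a level set of $(\bar\xi_0,\dots,\bar\xi_R)$ and $E'=E\cup E_{2b}$, it gives $\PP_C(\Lambda_{k+1}(A)\in E)\le\mu(E)+O(\delta)$. The $2^{R+1}$ level sets partition $X$, so the reverse inequalities follow.
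\end{proof}

Condition on the cube of generation $k+i-1$, which determines $\xi_1,\dots,\xi_{i-1}$, and apply Lemma \ref{law} to that cube. We obtain:
\begin{itemize}
\item[(I)] For $1\le i\le R$, up to an error $O(\delta)$ in total variation, the vector $(\xi_{i+1},\dots,\xi_{R+1})$ is independent of $(\xi_1,\dots,\xi_{i-1})$ and has the law of $(\bar\xi_0,\dots,\bar\xi_{R-i})$.
\end{itemize}
Now set
\[
f_j(C)=\PP_C(\xi_1=\dots=\xi_j=0),\qquad \lambda=\frac{\Phi_\kappa((R+1)T)}{\Phi_\kappa(RT)},\qquad \rho=(\kappa T)^{R/4}.
\]
By \eqref{lipschitz}, $\mu(H)\le\theta\kappa T$, and $\Phi_\kappa(RT)$ and $\lambda$ are both $1-O(\kappa T)$.

\begin{lemma}\label{replica}
For every tame cube $C$ we have $f_{R+1}(C)=\lambda f_R(C)+O(\rho^2)$.
\end{lemma}
\begin{proof}
Let $C'$ be another tame cube, with process $(\xi_i')$ taken independent of $(\xi_i)$. Put $y_i=\max(\xi_i,\xi'_i)$, so that $1-y_i=(1-\xi_i)(1-\xi_i')$. Then
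\begin{align*}
f_{R+1}(C)f_R(C')-f_R(C)f_{R+1}(C')&=\E\Big((\xi'_{R+1}-\xi_{R+1})\prod_{i=1}^R(1-y_i)\Big)\\
&=\sum_{I\subset\{1,\dots,R\}}(-1)^{\#I}\,\E\Big((\xi'_{R+1}-\xi_{R+1})\prod_{i\in I}y_i\Big).
\end{align*}
Suppose that $I$ omits some index $i$. By (I), exchanging $\xi_j$ with $\xi'_j$ for all $j>i$ changes the joint law of the variables with indices other than $i$ by $O(\delta)$. The exchange reverses the sign of the integrand, so the term is $O(\delta)$. The remaining term is at most $\E(y_2y_4\cdots y_R)$ in absolute value. By repeated use of (I), this is at most $(2\mu(H))^{R/2}+O(\delta)\lesssim\rho^2$.

Now average over the tame children $C'$ of $C$. By Lemma \ref{law}, the mean of $f_j(C')$ is $\Phi_\kappa(jT)+O(\delta)$ for $j=R,R+1$. Dividing by $\Phi_\kappa(RT)$ completes the proof.
\end{proof}

\subsection{From an approximate eigenfunction to the dimension}
On functions of tame cubes, define the positive operator
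\[
\cL f(C)=e^{-mnT}\sum_{C'\text{ a good child of }C}f(C').
\]
Then $\cL1=f_1$ and $\cL f_R=f_{R+1}$. Since $f_R$ may vanish, we must still convert the additive error in Lemma \ref{replica} into a multiplicative one.

\begin{lemma}\label{subsuper}
The functions $f_+=f_R+\rho$ and $f_-=\max(f_R-\rho,0)$ satisfy
\[
\cL f_+\le(\lambda+6\rho)f_+,\qquad \cL f_-\ge(\lambda-6\rho)f_-.
\]
Moreover, $f_-(C)>0$ whenever $f_1(C)>1/2$.
\end{lemma}
\begin{proof}
For small $\kappa$ we have $\lambda\ge3/4$, and Lemma \ref{replica} gives
\[
\cL f_+\le\lambda f_R+\rho(\tfrac14+f_1),\qquad \cL f_-\ge\lambda f_R-\rho(\tfrac14+f_1).
\]
Where $f_1\le1/2$, these inequalities and $\cL f_-\ge0$ yield $\cL f_+\le\lambda f_+$ and $\cL f_-\ge\lambda f_-$. Where $f_1>1/2$, Lemma \ref{law} gives $f_R\ge f_1-O(\kappa T)\ge1/3$. Hence $\rho(\frac14+f_1)\le6\rho f_R$ there, and the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finitetime}]
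It suffices to bound $\PD(\Bad(\kappa))$ from above and $\HD(\Bad^*(\kappa))$ from below.

\emph{Upper bound.} Let $\kappa'=\kappa e^{b\delta}$ with $b$ a large constant, and let $A\in\Bad(\kappa')$. Consider the nonzero vectors $v=(A\qq+\pp,\qq)$ of $u_A\Z^d$. None has $A\qq+\pp=0$, since its multiples would be infinitely many exceptions. Only finitely many have $\qq\ne0$ and $\Pi(v)\le\kappa'$. These, and the vectors with $\qq=0$, satisfy $\|g_tv\|\to\infty$ uniformly. All others satisfy $\|g_tv\|\ge\kappa^{1/d}$ for every $t$. So for large $k$ we have $\sys(\Lambda_k(A))\ge\kappa^{1/d}$, and $\Lambda_k(A)$ has no vector with $0<\Pi\le\kappa'$ and $\tau\ge-T-1$. By \eqref{samecube} and (D1), all cubes of large generation containing $A$ are good.

The number of chains of $j$ successive good descendants of a tame cube $C$ is
\[
e^{jmnT}\cL^j1(C)\le\rho^{-1}e^{jmnT}\cL^jf_+(C)\le2\rho^{-1}\big(e^{mnT}(\lambda+6\rho)\big)^j.
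\]
Thus $\Bad(\kappa')$ is covered by countably many sets of upper box dimension at most $mn+T^{-1}\log(\lambda+6\rho)$. Apply this with $\kappa e^{-b\delta}$ in place of $\kappa$ and the same $T$. By \eqref{lipschitz}, this changes $\lambda$ by $O(\delta)$. Hence
\[
\PD(\Bad(\kappa))\le mn+T^{-1}\log\lambda+O(\rho).
\]

\emph{Lower bound.} Since $\sys(u_A\Z^d)\gtrsim1$, every cube of generation $0$ is tame. If $A$ lies in a cube of generation $1$ that is not good, then (D1) shows that $\|A\qq+\pp\|^m\|\qq\|^n\le2\kappa$ for some $(\pp,\qq)$ with $0<\|\qq\|\le e^T$. The set of such $A$ in $[0,1]^{m\times n}$ has measure
\[
\lesssim\sum_{0<\|\qq\|\le e^T}\kappa\|\qq\|^{-n}\lesssim\kappa T.
\]
Therefore some cube $C_0$ of generation $0$ has $f_1(C_0)>1/2$, and so $f_-(C_0)>0$.

Give $C_0$ mass $1$, and divide the mass of each cube among its good children in proportion to $f_-$. By Lemma \ref{subsuper} and induction, this is well defined and a cube $C$ of generation $j$ receives mass at most
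\[
\frac{f_-(C)}{f_-(C_0)}\big(e^{mnT}(\lambda-6\rho)\big)^{-j}.
\]
By the mass distribution principle, the set of $A$ that lie in the closure of a good cube of every positive generation has Hausdorff dimension at least $mn+T^{-1}\log(\lambda-6\rho)$.

Take such an $A$, and let $v=(A\qq+\pp,\qq)$ with $\qq\ne0$. Tameness excludes $A\qq+\pp=0$. If $\tau(v)\ge0$, then goodness gives $\Pi(v)>\kappa$. If $\tau(v)<0$, then $\Pi(v)>\|\qq\|^d>\kappa$. Hence $A\in\Bad^*(\kappa)$.
\end{proof}

\section{A sieve by linearly independent tuples}\label{secsieve}

For $1\le r\le d$ let
\[
\Omega_r=\{v\in S^r:0\le\tau(v_1)<\dots<\tau(v_r)\},\qquad \Omega_r(T)=\{v\in\Omega_r:\tau(v_r)\le T\}.
\]
For $v\in\Omega_r$ with times $t_k=\tau(v_k)$, we use as coordinates the \emph{gaps} $s_0=t_1$, $s_j=t_{j+1}-t_j$ $(1\le j<r)$ and the vectors $\omega_k=g_{t_k}v_k\in S_{\{0\}}$. Write $|s|=\sum_js_j=t_r$. Since $g_t$ preserves volume, $dv=ds\,d\omega$, where by \eqref{volume} the measure $d\omega$ has total mass $(2\zeta(d)\theta)^r$.

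When $r=d$, define
\begin{equation}\label{ell}
\ell=\frac md\sum_{k>m}t_k-\frac nd\sum_{k\le m}t_k=\sum_{j=1}^{d-1}\ell_js_j,\qquad \ell_j=\frac{\min(jn,(d-j)m)}d.
\end{equation}
Laplace expansion along the first $m$ rows gives
\begin{equation}\label{laplace}
\det v=e^{\ell}\Delta(v),\qquad \Delta(v)=\sum_{\#J=m}c_J(\omega)\exp\Big(\sum_{k\le m}t_k-\sum_{k\in J}t_k\Big),
\end{equation}
where each $c_J(\omega)$ is, up to sign, a product of two minors of $\omega$. Thus $\Delta$ is a polynomial in $e^{-s_1},\dots,e^{-s_{d-1}}$ whose coefficients are bounded functions of $\omega$.

\begin{definition}
A nonzero $a\in\Q^r$ \emph{precedes} $v\in\Omega_r$ if $a\cdot v\in S$ and
\[
0\le\tau(a\cdot v)<\tau(v_k)\quad\text{for all }k\in\supp a.
\]
We call $a$ \emph{thin} if $\#\supp a<d$, which is automatic when $r<d$. With $e_k$ the standard basis vectors, put
\[
\cB^0=\bigcup_{k=1}^r(\Q\setminus\Z)e_k,\qquad \cB(v)=\cB^0\cup\{a:a\text{ is thin and precedes }v\}.
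\]
\end{definition}

Note that $\Gamma_v\cap\cB^0=\emptyset$ if and only if every $v_k$ is primitive in $\Lambda$. The terms of our sieve are
\[
W_r(L,T)=2^{-r}\,\E_L\sideset{}{^*}\sum_{v\in\Lambda^r\cap\Omega_r(T)}[\Gamma_v\cap\cB(v)=\emptyset].
\]

\begin{proposition}\label{sieve}
For $\kappa\le1$ and $T\ge1$ we have $W_d(L,T)\lesssim(\kappa T)^d$ and
\[
\Phi_\kappa(T)=1+\sum_{r=1}^d(-1)^rW_r(L,T)+O(\kappa^{d+1}T^{2d+1}).
\]
\end{proposition}

The proof needs a volume estimate, which will be used again in Section \ref{secstable}.

\begin{lemma}\label{boxes}
Let $t,t_1,\dots,t_r\in\R$ and $0\ne a\in\R^r$. Put
\[
M_1=\max_k|a_k|e^{-n(t_k-t)/d},\qquad M_2=\max_k|a_k|e^{m(t_k-t)/d}.
\]
The set of $v\in\prod_kS_{[t_k,t_k+1]}$ with $a\cdot v\in S_{[t,t+1]}$ has volume $\lesssim\min(1,M_1^{-m})\min(1,M_2^{-n})$.
\end{lemma}
\begin{proof}
Applying $g_t$, we may assume $t=0$. By \eqref{sizes}, $S_{[t_k,t_k+1]}$ lies in a product of two balls of radii $\asymp e^{-nt_k/d}$ and $\asymp e^{mt_k/d}$, and this product has volume $\asymp1$. Let the $x_k$ and $y_k$ be independent and uniform in these balls. Conditioning on all variables but the one attaining the maximum, we see that $\|\sum a_kx_k\|\lesssim1$ has probability $O(M_1^{-m})$, and that $\|\sum a_ky_k\|\lesssim1$ has probability $O(M_2^{-n})$. These two events are independent.
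\end{proof}

\begin{proof}[Proof of Proposition \ref{sieve}]
Let $\cF$ be the finite set of primitive vectors of $\Lambda\cap S_{[0,T]}$, taken up to sign. Since $S_{[0,T]}$ is star-shaped, $\cF$ is empty exactly when $\Lambda\cap S_{[0,T]}$ is. Almost surely the elements of $\cF$ have distinct times, because the level sets of $\tau$ are null cones. Call $E\subset\cF$ \emph{unbroken} if it is linearly independent and, when it is listed in order of time as a tuple $v$, no element of $\Gamma_v$ precedes $v$. The empty set is unbroken. Whitney's identity in this setting is
\begin{equation}\label{whitney}
[\cF=\emptyset]=\sum_{E\text{ unbroken}}(-1)^{\#E}.
\end{equation}
To check it, suppose that $\cF$ has an earliest element $w$. Subsets of unbroken sets are unbroken. If $E$ is unbroken and $w\notin E$, then $w$ is not in the span of $E$, since its coefficient vector would precede $E$. A vector preceding $E\cup\{w\}$ cannot involve $w$, since no vector of $\Lambda\cap S$ has time in $[0,\tau(w))$. Hence $E\cup\{w\}$ is unbroken. Adding or removing $w$ therefore pairs off the terms of \eqref{whitney}.

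Take expectations in \eqref{whitney}. The expected number of unbroken sets of size $r<d$ is $W_r$. For $r=d$ it differs from $W_d$ by at most $\mathcal E(L)$, the expected number of independent $v\in\Lambda^d\cap\Omega_d(T)$ such that $a\cdot v\in S_{[0,T]}$ for some $a\in\Gamma_v$ with no zero entry. Shrinking a lattice does not decrease this count, so $\mathcal E(L)\le\int_{L-1}^L\mathcal E$. By \eqref{meantop},
\[
\mathcal E(L)\lesssim\kappa^d\sum_{a\in(\Q\setminus\{0\})^d}\int_{\Omega_d(T)}[a\cdot v\in S_{[0,T]}]\sum_{\substack{\Gamma\ni a\\ \kappa|\det v|\le D(\Gamma)\le e\kappa|\det v|}}D(\Gamma)^{-d}\;dv.
\]
Write $a=b/q$, where $q$ is the least common denominator. Then $\Z^d+\Z a$ contains $\Z^d$ with index $q$. By \eqref{zeta}, the inner sum is $O(q^{-d})$, and it is empty unless $q\le e\kappa|\det v|$. In the latter case Cramer's rule gives $|b_k|\lesssim e^{dT}$, since all vectors of $S_{[0,T]}$ have norm at most $e^T$.

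Now fix the integer parts $t_1\le\dots\le t_d$ of the times of the $v_k$, and the integer part $t$ of $\tau(a\cdot v)$. There are $O(T^{d+1})$ choices. Define $\ell$ from these $t_k$ by \eqref{ell}. By \eqref{laplace} we have $q\lesssim\kappa e^\ell$. In Lemma \ref{boxes}, bound the $m$ factors $M_1$ from below using the indices $k\le m$, and the $n$ factors $M_2$ using the indices $k>m$. This gives
\[
M_1^mM_2^n\ge e^\ell\prod_k|a_k|=e^\ell q^{-d}\prod_k|b_k|.
\]
So each choice contributes
\[
\lesssim\kappa^d\sum_{q\lesssim\kappa e^\ell}\ \sum_{0<|b_1|,\dots,|b_d|\lesssim e^{dT}}\frac{e^{-\ell}}{|b_1\cdots b_d|}\lesssim\kappa^{d+1}T^d,
\]
and $\mathcal E(L)\lesssim\kappa^{d+1}T^{2d+1}$. The same use of \eqref{meantop} and \eqref{zeta}, with no condition involving $a$, bounds the expected number of all independent $v\in\Lambda^d\cap\Omega_d(T)$ by $O(\kappa^d\vol\Omega_d(T))$. Hence $W_d\lesssim(\kappa T)^d$.
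\end{proof}

\section{Approximations at widely separated times}\label{secstable}

We now show that the sieve weights converge exponentially fast when any one gap grows. The first step is to sum over types.

\begin{lemma}\label{mobius}
Let $1\le r\le d$. For every set $\cB\subset\Q^r$ of thin vectors there is a function $\Psi(\cB,\sigma)$, holomorphic and bounded on $\Re\sigma\ge-1/4$ uniformly in $\cB$, with the following properties.
\begin{itemize}
\item[(i)] If also $\Re\sigma>r-d$, then
\[
\sum_{\Gamma\in\cG_r}[\Gamma\cap\cB=\emptyset]\,D(\Gamma)^{-d-\sigma}=Z_r(d+\sigma)\Psi(\cB,\sigma).
\]
\item[(ii)] If $\cB$ and $\cB'$ contain the same vectors of denominator at most $Q$, then $|\Psi(\cB,\sigma)-\Psi(\cB',\sigma)|\lesssim Q^{-1/8}$.
\item[(iii)] $\Psi(\cB^0,\sigma)=\zeta(d+\sigma)^{-r}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\bar\cB$ be the image of $\cB$ in $\Q^r/\Z^r$, and let $\nu(\Gamma)$ be the sum of $(-1)^{\#E}$ over the subsets $E\subset\bar\cB$ that generate $\Gamma/\Z^r$. By inclusion--exclusion,
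\begin{equation}\label{inversion}
[\Gamma\cap\cB=\emptyset]=\sum_{\Z^r\subset\Gamma'\subset\Gamma}\nu(\Gamma').
\end{equation}
Define $\Psi(\cB,\sigma)=\sum_\Gamma\nu(\Gamma)D(\Gamma)^{-d-\sigma}$.

Call $\Gamma$ thin if it is generated by $\Z^r$ and thin vectors. Then $\nu$ is supported on thin lattices. M\"obius inversion of \eqref{inversion} gives
\[
|\nu(\Gamma)|\le M(\Gamma):=\sum_{\Z^r\subset\Gamma'\subset\Gamma}|\Mob(\Gamma',\Gamma)|,
\]
where $\Mob$ is the M\"obius function of the poset $\cG_r$. We claim that
\begin{equation}\label{majorant}
\sum_{\Gamma\text{ thin}}M(\Gamma)D(\Gamma)^{-d+3/8}<\infty.
\end{equation}

The function $\Mob(\Gamma',\Gamma)$ is multiplicative over the primary components of $\Gamma/\Gamma'$. On a $p$-group it equals $(-1)^kp^{k(k-1)/2}$ if the group is $(\Z/p)^k$, and is zero otherwise; see \cite[\S\S3.8--3.10]{Stanley}. Thus $M$ is multiplicative, and \eqref{zeta} and the Gaussian binomial theorem give
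\[
\sum_{k\ge0}z^k\sum_{D(\Gamma)=p^k}M(\Gamma)=\prod_{i=0}^{r-1}\frac{1+p^iz}{1-p^iz}.
\]
Take $z=p^{-d+3/8}$. Then $p^iz\le p^{-5/8}$, so the terms with $k\ge2$ total $O(p^{-5/4})$. There are only $O(p^{d-2})$ thin lattices of index $p$, each with $M=2$, and they contribute $O(p^{-13/8})$. The primary components of a thin lattice are thin. So the sum in \eqref{majorant} is at most $\prod_p(1+O(p^{-5/4}))$, which proves the claim.

Holomorphy and boundedness follow from \eqref{majorant}, and (i) follows from \eqref{inversion} and \eqref{zeta}. The coefficient $\nu(\Gamma)$ depends only on the elements of $\cB$ of denominator at most $D(\Gamma)$, so \eqref{majorant} also gives (ii). Finally,
\[
[\Gamma\cap\cB^0=\emptyset]=\prod_{k=1}^r\ \sum_{q:\,e_k/q\in\Gamma}\Mob(q),
\]
where $\Mob(q)$ is the ordinary M\"obius function. Comparing this with \eqref{inversion} gives (iii).
\end{proof}

Next, a thin linear relation rarely links vectors of $S$ whose times are far apart. Say that $v\in\Omega_r$ is \emph{$(Q,u)$-exceptional} if there is a thin $a\in\Q^r$ of denominator at most $Q$ such that $a\cdot v\in S$ and $|\tau(a\cdot v)-\tau(v_k)|\ge u$ for some $k\in\supp a$.

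\begin{lemma}\label{local}
The set of $(Q,u)$-exceptional $v$ whose gap vector lies in a given unit cube has volume $O(Q^{d+1}e^{-u/(4d)})$.
\end{lemma}
\begin{proof}
It suffices to consider $v\in\prod_kS_{[t_k,t_k+1]}$. Let $a=b/q$ with $b\in\Z^r$, let $k\in\supp a$, and let $t\in\Z$. Denote by $V$ the volume in Lemma \ref{boxes}. Since $M_1^mM_2^n\ge|a|^d$, we have $V\lesssim q^d|b|^{-d}$. Using only $M_1$ if $t\ge t_k$, and only $M_2$ otherwise, we also have
\[
V\lesssim q^de^{-mn|t-t_k|/d}\le q^de^{-|t-t_k|/2}.
\]
The geometric mean of these bounds, with weights $1-\frac1{2d}$ and $\frac1{2d}$, is
\[
q^d\,|b|^{-d+1/2}\,e^{-|t-t_k|/(4d)}.
\]
The sum over $b$ converges because $b$ has at most $d-1$ nonzero entries. It remains to sum over $k$, over $q\le Q$, and over $|t-t_k|\ge u-1$.
\end{proof}

\begin{definition}
A function $F$ of $s=(s_0,\dots,s_{r-1})\in[0,\infty)^r$ is \emph{$(B,\eta)$-stable} if for every unit cube $U=s^*+[0,1]^r$ in its domain, every $j$, and every $h\in[0,1]$,
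\[
\|F\|_{L^1(U)}\le B,\qquad \|F(\cdot+he_j)-F\|_{L^1(U)}\le Be^{-\eta s^*_j}.
\]
\end{definition}

\begin{lemma}\label{decomposition}
A $(B,\eta)$-stable function can be written as $F(s)=\sum_{I\subset\{0,\dots,r-1\}}F_I(s_I)$, where $s_I=(s_j)_{j\in I}$ and
\[
\int|F_I(s_I)|\,e^{\eta|s_I|/(2r)}\,ds_I\lesssim_\eta B.
\]
The constant $F_\emptyset$ is the limit of $\int_{s^*+[0,1]^r}F$ as $\min_js^*_j\to\infty$. If $F\in L^1_{\rm loc}$ depends holomorphically on a parameter, with $\eta$ fixed and $B$ locally bounded, then so do the $F_I$.
\end{lemma}
\begin{proof}
As $h\to\infty$, the translates $F(\cdot+he_j)$ converge in $L^1_{\rm loc}$ to a function $E_jF$ that does not depend on $s_j$. Summing a geometric series gives $\|F-E_jF\|_{L^1(U)}\lesssim_\eta Be^{-\eta s^*_j}$. The function $E_jF$ is again $(B,\eta)$-stable. The convergence is uniform in the other coordinates of $s^*$ and locally uniform in the parameter, so the operators $E_j$ commute and preserve holomorphy. Put
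\[
F_I=\prod_{j\in I}(1-E_j)\prod_{j\notin I}E_j\,F.
\]
These functions sum to $F$. Any of the factors $1-E_j$ may be applied last, so
\[
\|F_I\|_{L^1(U)}\lesssim_\eta B\exp\big(-\eta\max_{j\in I}s^*_j\big)\le Be^{-\eta|s^*_I|/r}.
\]
Sum over the unit cubes with integer corners.
\end{proof}

We apply this to the functions
\begin{align*}
F^{(r)}(s)&=2^{-r}\int\Psi(\cB(v),0)\,d\omega&&(1\le r\le d),\\
F(s,\sigma)&=2^{-d}\int\Psi(\cB(v),\sigma)\,|\Delta(v)|^\sigma\,d\omega&&(r=d,\ |\Re\sigma|\le\tfrac1{4d}).
\end{align*}
Note that $F(s,0)=F^{(d)}(s)$.

\begin{proposition}\label{stable}
For some $\eta_0>0$, the functions $F^{(r)}$ are $(O(1),\eta_0)$-stable, and $F(\cdot,\sigma)$ is $(O(1+|\sigma|),\eta_0)$-stable and holomorphic in $\sigma$. Moreover $F^{(r)}_\emptyset=\theta^r$. The same statements hold if $\cB(v)$ is replaced by $\cB^0$.
\end{proposition}
\begin{proof}
Fix $U=s^*+[0,1]^r$, $j$ and $h\in[0,1]$. All volumes and norms in this proof are taken over $\{v:s\in U\}$, which has bounded volume. Increasing $s_j$ by $h$ replaces $v$ with
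\[
v'=(v_1,\dots,v_j,g_{-h}v_{j+1},\dots,g_{-h}v_r).
\]
Let $u=s_j^*/2$ and $Q=\exp(s^*_j/(16d(d+1)))$. By Lemma \ref{local}, outside a set of volume $O(e^{-s_j^*/(16d)})$ neither $v$ nor $v'$ is $(Q,u)$-exceptional.

For such $v$, let $a$ be a thin vector of denominator at most $Q$ with $a\cdot v\in S$ or $a\cdot v'\in S$. The times indexed by $\supp a$ differ by less than $2u$. So $\supp a$ is contained in $\{1,\dots,j\}$ or in $\{j+1,\dots,r\}$. In the first case $a\cdot v'=a\cdot v$. In the second case $a\cdot v'=g_{-h}(a\cdot v)$, and both vectors have time greater than $\tau(v_{j+1})-u\ge0$. In either case, $a$ precedes $v$ if and only if it precedes $v'$. Lemma \ref{mobius} now gives
\begin{equation}\label{psistable}
\|\Psi(\cB(v'),\sigma)-\Psi(\cB(v),\sigma)\|_{L^2}\lesssim e^{-cs_j^*}.
\end{equation}
This proves that $F^{(r)}$ is stable.

Now let $r=d$. By \eqref{laplace}, $\Delta$ is bounded and $|\Delta(v')-\Delta(v)|\lesssim e^{-s_j^*}$. We also have
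\begin{equation}\label{remez}
\vol\{|\Delta|\le\varepsilon\}\lesssim\varepsilon^{1/d}.
\end{equation}
Indeed, let $t_k^*$ and $\ell^*$ be the values of $t_k$ and $\ell$ at $s^*$. The variables $g_{t_k^*}v_k$ range over a fixed bounded set. In these variables $e^{-\ell^*}\det v$, whose modulus is comparable to $|\Delta|$, is a polynomial of degree $d$ with a coefficient equal to $1$. So \eqref{remez} follows from the Remez inequality of \cite{BG}: on a fixed ball, a nonzero polynomial $f$ of degree $d$ satisfies $|f|\le\varepsilon\sup|f|$ on a set of volume $O(\varepsilon^{1/d})$.

By \eqref{remez}, the functions $|\Delta|^\sigma$ with $|\Re\sigma|\le1/(4d)$ have a common majorant of bounded $L^2$ norm. This gives the $L^1$ bound on $F$ and its holomorphy. Apply the mean value theorem where $|\Delta(v)|,|\Delta(v')|>\varepsilon$, and Cauchy--Schwarz elsewhere. We get
\[
\big\||\Delta(v')|^\sigma-|\Delta(v)|^\sigma\big\|_{L^1}\lesssim|\sigma|\varepsilon^{-2}e^{-s_j^*}+\varepsilon^{1/(2d)}.
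\]
Taking $\varepsilon=e^{-s_j^*/4}$ and combining with \eqref{psistable} proves that $F(\cdot,\sigma)$ is stable.

Finally, fix $Q$ and let $u=\min_js_j^*/2\to\infty$. If $v$ is not $(Q,u)$-exceptional, every thin $a$ of denominator at most $Q$ with $a\cdot v\in S$ has a single nonzero entry, and so does not precede $v$. Lemmas \ref{mobius} and \ref{local} then give
\[
F^{(r)}_\emptyset=2^{-r}\zeta(d)^{-r}(2\zeta(d)\theta)^r+O(Q^{-1/8}).
\]
Let $Q\to\infty$. When $\cB(v)$ is replaced by $\cB^0$, the function $\Psi$ is independent of $v$ and the same proof applies.
\end{proof}

For $1\le r\le d$ define
\begin{equation}\label{wr}
w_r(T)=2^{-r}\int_{\Omega_r(T)}\Psi(\cB(v),0)\,dv=\int_{|s|\le T}F^{(r)}(s)\,ds.
\end{equation}

\begin{corollary}\label{lowrank}
For $r<d$ we have $W_r(L,T)=\kappa^rw_r(T)$. For $r\le d$ there is a real polynomial $\tilde w_r$ such that $w_r(T)=\tilde w_r(T)+O(e^{-cT})$.
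\end{corollary}
\begin{proof}
The first statement follows from \eqref{meanlow} and Lemma \ref{mobius}(i). For the second, Lemma \ref{decomposition} gives
\[
w_r(T)=\sum_I\int_{|s_I|\le T}F^{(r)}_I(s_I)\frac{(T-|s_I|)^{r-\#I}}{(r-\#I)!}\,ds_I.
\]
Removing the restriction $|s_I|\le T$ yields a polynomial and changes the value by $O(e^{-cT})$.
\end{proof}

\section{The logarithmic term}\label{seclog}

\begin{proposition}\label{toprank}
There are $\eta>0$ and a real polynomial $P_0$ of degree $d-1$, with leading coefficient \eqref{leading}, such that for large $L$ and $L^2\le T_1<T_2\le L^4$,
\[
\kappa^{-d}\big(W_d(L,T_2)-W_d(L,T_1)\big)=w_d(T_2)-w_d(T_1)-(T_2-T_1)P_0(L)+O(\kappa^\eta).
\]
\end{proposition}

\begin{proof}
Keeping $T_1,T_2$ fixed, define for all real $x$
\[
G(x)=e^{dx}\big(W_d(x,T_2)-W_d(x,T_1)\big).
\]
Since $\cB(v)$ does not depend on $T$, the difference counts tuples with $T_1<\tau(v_d)\le T_2$. In particular $G\ge0$. Fix $0<\beta<1/(4d)$ so small that $\beta\ell_j\le\eta_0/(4d)$ for all $j$.

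\emph{Step 1: the Laplace transform.} For $0<\Re\sigma\le\beta$, formulas \eqref{meantop} and \eqref{laplace} and Lemma \ref{mobius}(i) give
\[
\int_\R e^{\sigma x}G(x)\,dx=\cZ(\sigma)J(\sigma),
\]
where
\[
\cZ(\sigma)=\frac{\zeta(1+\sigma)\zeta(2+\sigma)\cdots\zeta(d+\sigma)}{\zeta(2)\cdots\zeta(d)},\qquad J(\sigma)=\int_{T_1<|s|\le T_2}F(s,\sigma)e^{\sigma\ell}\,ds.
\]
For real $\sigma$ all terms are nonnegative, and this case justifies the computation for complex $\sigma$. In the strip $|\Re\sigma|\le\beta$, the only singularity of $\cZ$ is a simple pole at $0$ with residue $1$, and $|\cZ(\sigma)|\lesssim1+|\sigma|$ away from it. The function $J$ is holomorphic and bounded in the strip, and $J(0)=w_d(T_2)-w_d(T_1)$.

\emph{Step 2: the line $\Re\sigma=-\beta$.} Insert the decomposition $F=\sum_IF_I$ of Lemma \ref{decomposition}. On this line $e^{\sigma\ell}$ decays exponentially in $s_1,\dots,s_{d-1}$. A term with $0\in I$ therefore decays exponentially in all variables, and contributes $O((1+|\sigma|)e^{-cT_1})$. In a term with $0\notin I$, integration over $s_0$ gives a factor in $[0,T_2-T_1]$, which equals $T_2-T_1$ when $s_1+\dots+s_{d-1}\le T_1$. Hence
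\begin{equation}\label{Jleft}
J(\sigma)=(T_2-T_1)\cA(\sigma)+O\big((1+|\sigma|)T_2e^{-cT_1}\big),
\end{equation}
where
\begin{equation}\label{Adef}
\cA(\sigma)=\sum_{I\subset\{1,\dots,d-1\}}\ \prod_{\substack{1\le j<d\\ j\notin I}}\frac{-1}{\sigma\ell_j}\ \int F_I(s_I,\sigma)\exp\Big(\sigma\sum_{j\in I}\ell_js_j\Big)ds_I.
\end{equation}
By the choice of $\beta$, formula \eqref{Adef} defines a meromorphic function on the whole strip. Its only pole is at $0$, and $|\cA(\sigma)|\lesssim1+|\sigma|$ away from it. By Proposition \ref{stable}, its leading term at $0$ is $\theta^d(-\sigma)^{-(d-1)}/\prod_j\ell_j$. Consequently
\begin{equation}\label{P0}
P_0(x):=\Res_{\sigma=0}\ \cZ(\sigma)\cA(\sigma)e^{-\sigma x}
\end{equation}
is a real polynomial of degree $d-1$ with leading coefficient $\theta^d/((d-1)!\prod_j\ell_j)$. This equals \eqref{leading}, because
\[
\prod_{j=1}^{d-1}\ell_j=m!\Big(\frac nd\Big)^m(n-1)!\Big(\frac md\Big)^{n-1}=\frac{(m-1)!\,(n-1)!\,m^nn^m}{d^{\,d-1}}.
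\]

\emph{Step 3: inversion.} Let $\varepsilon=\kappa^{\beta/4}$. Let $\varphi$ be a smooth probability density supported in $[0,\varepsilon]$, obtained by rescaling a fixed one. Then $\hat\varphi(\sigma)=\int e^{\sigma x}\varphi(x)\,dx$ is $O((1+\varepsilon|\sigma|)^{-4})$ in the strip. So the integral of $(1+|\sigma|)^2|\hat\varphi(\sigma)|$ along a vertical line in the strip is $O(\varepsilon^{-3})$. Fourier inversion gives
\[
(G*\varphi)(x)=\frac1{2\pi i}\int_{\Re\sigma=\beta}\cZ(\sigma)J(\sigma)\hat\varphi(\sigma)e^{-\sigma x}\,d\sigma.
\]
Move the contour to $\Re\sigma=-\beta$, collecting the residue $J(0)$. Substitute \eqref{Jleft}, and move the integral containing $\cA$ back to $\Re\sigma=\beta$. For $L\le x\le L+\varepsilon$ this yields
\begin{equation}\label{smoothed}
\begin{split}
(G*\varphi)(x)&=J(0)-(T_2-T_1)(P_0*\varphi)(x)+O\big(\varepsilon^{-3}T_2(e^{-\beta L}+e^{\beta L-cT_1})\big)\\
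&=J(0)-(T_2-T_1)P_0(L)+O(\kappa^{\beta/5}).
\end{split}
\end{equation}

\emph{Step 4: removing the smoothing.} Define $G^0$ like $G$, with $\cB^0$ in place of $\cB(v)$. It satisfies \eqref{smoothed} with its own main term, and both main terms are bounded by a power of $L$. The function $G^0$ counts tuples of primitive vectors, and $G^0-G$ counts those among them that are preceded by a thin element of $\Gamma_v$. Neither count decreases when the lattice shrinks. So for $\tilde G=G^0$ and for $\tilde G=G^0-G$, the function $e^{-dx}\tilde G(x)$ is nonnegative and nonincreasing. It follows that
\[
e^{-d\varepsilon}(\tilde G*\varphi)(L+\varepsilon)\le\tilde G(L)\le e^{d\varepsilon}(\tilde G*\varphi)(L).
\]
Thus $G^0(L)$ and $(G^0-G)(L)$ equal their main terms up to $O(\kappa^{\beta/5})$. Subtracting proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

Let $\eta$ be as in Proposition \ref{toprank}, decreased if necessary so that $\eta<1$, and write $\equiv$ for equality up to $O(\kappa^{d+\eta})$. Define polynomials $K_r$ by the identity of formal power series in $z$
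\begin{equation}\label{cumulants}
-\log\Big(1+\sum_{r=1}^d(-z)^r\tilde w_r(T)\Big)=\sum_{r\ge1}K_r(T)z^r.
\end{equation}
Take $R=4(d+1)$, and let $T$ be either $T_0=\log\lceil e^{L^2}\rceil$ or $2T_0$. Put $T_1=RT$ and $T_2=(R+1)T$. Proposition \ref{sieve} and Corollary \ref{lowrank} give, for $i=1,2$,
\[
-\log\Phi_\kappa(T_i)\equiv\sum_{r=1}^dK_r(T_i)\kappa^r-(-1)^d\big(W_d(L,T_i)-\kappa^dw_d(T_i)\big),
\]
since every omitted term is $O(\kappa^{d+1}L^{O(1)})$. By Theorem \ref{finitetime} and Proposition \ref{toprank},
\begin{equation}\label{almost}
mn-\HD(\Bad(\kappa))\equiv\sum_{r=1}^dk_r(T)\kappa^r+(-1)^d\kappa^dP_0(L),
\end{equation}
where $k_r$ is the polynomial
\[
k_r(T)=\frac{K_r((R+1)T)-K_r(RT)}T.
\]

The left side of \eqref{almost} does not depend on the choice of $T$, so
\[
\sum_{r=1}^d\big(k_r(2T_0)-k_r(T_0)\big)\kappa^r\equiv0.
\]
Suppose that one of $k_1,\dots,k_d$ is nonconstant, and let $r$ be the least such index. Since $T_0\sim L^2$, the $r$th summand has modulus $\gtrsim\kappa^r$, and the later ones are $O(\kappa^{r+1}L^{O(1)})$. This is a contradiction. Hence $k_1,\dots,k_d$ are constant, which means that $K_1,\dots,K_d$ have degree at most one. So \eqref{almost} is the formula \eqref{mainformula}, with
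\begin{equation}\label{coefficients}
a_r=K_r'\quad(1\le r\le d),\qquad P(x)=-a_d+(-1)^{d-1}P_0(-x).
\end{equation}
The polynomials $P$ and $P_0$ have the same leading coefficient. Theorem \ref{finitetime} gives the same expansion for $\Bad^*(\kappa)$ and for packing dimension.

For $r=1$ nothing precedes $v$, so $w_1(T)=\theta T$ and $a_1=\theta$. Next, \eqref{cumulants} gives $K_2=\frac12\theta^2T^2-\tilde w_2$. By Lemma \ref{mobius}(iii), $\frac12\theta^2T^2$ is the value of \eqref{wr} for $r=2$ with $\cB^0$ in place of $\cB(v)$. For $d\ge3$, Lemma \ref{mobius}(i) therefore gives
\begin{equation}\label{a2limit}
a_2=\lim_{T\to\infty}\frac1{4Z_2(d)\,T}\sum_{\substack{\Gamma\in\cG_2\\ \Gamma\cap\cB^0=\emptyset}}D(\Gamma)^{-d}\vol\{v\in\Omega_2(T):\text{some }a\in\Gamma\text{ precedes }v\}.
\end{equation}
Choose small $x,y$ with $\|y\|=2\|x\|>0$, and let $v_1=(x,y)$ and $v_2=(-x,3y/2)$. Then $v_2-v_1=(-2x,y/2)$, all three vectors lie in the interior of $S$, and
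\[
\tau(v_2-v_1)<\tau(v_1)<\tau(v_2).
\]
These conditions are open and invariant under $g_t$. Hence the set of $v\in\Omega_2(T)$ preceded by $(-1,1)$ has volume $\gtrsim T$ for large $T$. The term $\Gamma=\Z^2$ of \eqref{a2limit} now shows that $a_2>0$. \qed

\section{Directions for further research}\label{secopen}

Theorem \ref{finitetime} turns every question about higher terms of $\HD(\Bad(\kappa))$ into a question about lattice points in a bounded region. We mention three problems that we have not resolved.
\begin{itemize}
\item What is the best exponent $\eta$ in \eqref{mainformula}? The sieve itself is accurate up to $\kappa^{d+1}$ times a power of $|\log\kappa|$. Singularities of $\cA(\sigma)$ with $0<\Re\sigma<1$, if there are any, could produce nonintegral powers of $\kappa$.
\item Does $a_2$ have a closed form for some pair of norms with $d\ge3$, and what are the signs of $a_3,\dots,a_{d-1}$?
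\item At which order does the first logarithm appear for approximation over number fields, or on quadrics? The arguments of Section \ref{secfinite} use little beyond equidistribution and conformality, but the sieve would need new mean value formulas.
\end{itemize}

\appendix
\section{Computation of coefficients}\label{appendix}

\subsection{The coefficient $a_2$ for $d\ge3$}
If $\Gamma\in\cG_2$ misses $\cB^0$, then both coordinate projections of $\Gamma/\Z^2$ are injective. So $\Gamma=\Z^2+\Z(1,b)/q$, where $q=D(\Gamma)$ and $b\in(\Z/q)^\times$ is unique. Conversely, each such lattice misses $\cB^0$.

Let $U_{q,b}$ be the set of $(v_1,v_2)\in\Omega_2$ with $\tau(v_1)\le1$ such that the group generated by $v_1$, $v_2$ and $(v_1+bv_2)/q$ contains some $w\in S$ with $\tau(w)<\tau(v_1)$. In \eqref{a2limit}, write $\tau(v_1)=uT$ with $0<u<1$. The restrictions $\tau(w)\ge0$ and $\tau(v_2)\le T$ become $\tau(v_1)-\tau(w)\le uT$ and $s_1\le(1-u)T$. They weaken monotonically and disappear as $T\to\infty$. By $g_t$-invariance and monotone convergence,
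\begin{equation}\label{a2}
a_2=\frac1{4\zeta(d)\zeta(d-1)}\sum_{q=1}^\infty\frac1{q^d}\sum_{b\in(\Z/q)^\times}\vol(U_{q,b}).
\end{equation}
In particular, this series converges.

\subsection{The case $m=n=1$}
Take both norms to be the absolute value, so that $\theta=1/\zeta(2)$. A thin vector has at most one nonzero entry, so $\cB(v)=\cB^0$. Hence $w_2(T)=\theta^2T^2/2$, and $a_2=0$ in \eqref{coefficients}.

We have $\omega_k=(\pm\sqrt{\Pi_k},\pm\sqrt{\Pi_k})$ with $\Pi_k=\Pi(v_k)$. Under the probability measure $\frac14\,d\omega$, the four signs and the numbers $\Pi_1,\Pi_2\in(0,1]$ are independent and uniform. Moreover $\ell=s_1/2$ and $|\Delta|=\sqrt{\Pi_1\Pi_2}\,(1\pm e^{-s_1})$, each sign having probability $1/2$. So for small negative $\sigma$,
\[
\cA(\sigma)=\frac1{\zeta(2+\sigma)^2(1+\sigma/2)^2}\int_0^\infty e^{\sigma s/2}\,\frac{(1+e^{-s})^\sigma+(1-e^{-s})^\sigma}2\,ds.
\]
The integral is $-2/\sigma$ plus a function that is holomorphic near $0$ and vanishes at $0$. Since $\zeta(1+\sigma)=\sigma^{-1}+\gamma+O(\sigma)$,
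\[
\cZ(\sigma)\cA(\sigma)=-\frac{2\theta^2}{\sigma^2}\Big(1+\Big(\gamma-\frac{\zeta'(2)}{\zeta(2)}-1\Big)\sigma+O(\sigma^2)\Big).
\]
By \eqref{P0} and \eqref{coefficients},
\[
P(x)=-P_0(-x)=2\theta^2\Big(x-1+\gamma-\frac{\zeta'(2)}{\zeta(2)}\Big).
\]
As $2\theta^2=72/\pi^4$, this proves \eqref{dimone}.

\end{document}
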